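# On higher order differential calculus over normal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=\operatorname{Spec}A$ be a normal complex affine variety. Vector fields on $X$ lift to a resolution of singularities, but operators of higher order in general do not. We prove that $X$ has a projective birational model with log terminal singularities to which all differential and polydifferential operators lift. Consequently $X$ has rational singularities if the ring $\mathrm{Diff}(A)$ is simple, and a $\mathbb Q$-Gorenstein $X$ is log terminal if $A$ is a simple $\mathrm{Diff}(A)$-module. For normal surfaces, either condition characterizes quotient singularities.

We also prove the conjectured characteristic zero analogue of a theorem of K. Smith: if $X$ is of log canonical type and $A$ is a simple $\mathrm{Diff}(A)$-module, then $X$ is of klt type.

**Contents**

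1. Introduction
2. Polydifferential operators and their poles
3. Positivity of polar divisors
4. Lifting of differential calculus
5. Varieties of log canonical type
6. Appendix

## 1 Introduction

In Vinogradov's approach, differential calculus over a commutative algebra $A$ consists of functors such as $\mathrm{Diff}_k$ and $\mathrm D_\sigma$, together with the modules of jets and of higher forms $\Lambda^\sigma$ that represent them. Vezzosi and Vinogradov [VV] showed that on a smooth variety the higher forms produce no new cohomology, and noted that this fails for singular varieties. This raises the question of what higher order calculus says about a singularity. Derivations alone can be misleading, since there is a singular normal surface on which they form a free module [O].

Two standard non-degeneracy conditions involve all orders at once. One is the simplicity of the ring $\mathrm{Diff}(A)$. The other, which is weaker, is *D-simplicity*: every nonzero function is sent to $1$ by some differential operator.

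For curves, the ring is simple exactly when the normalization is injective [SS]. It is simple for finite quotient singularities [Ka], while the cone over a plane cubic is not even D-simple [BGG]. Levasseur and Stafford [LS] asked how simplicity is related to rational singularities, and Van den Bergh [VdB] proved that simplicity of the ring implies the Cohen–Macaulay property. In characteristic $p$, Smith [Sm] proved that an $F$-split D-simple ring is strongly $F$-regular.

The closest results in characteristic zero concern cones. Hsiao [Hs] related D-simplicity of a cone to bigness of the tangent bundle of its base. Mallory [Ma] proved that a D-simple cone over a smooth variety, embedded by a multiple of its canonical divisor, has rational singularities; see also [BJN]. The characteristic zero analogue of Smith's theorem appears as Conjecture 1.2 in [Ki]. There D-simplicity is shown to imply klt type in the presence of a dense set of specializations of klt type.

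Away from cones there is no grading to exploit, and one would like to work on a resolution. This is possible for vector fields [GKK, Cor. 4.7]. But already $\partial_x^2$ on $\mathbb C^2/\pm1$ acquires a pole along the exceptional curve.

Our main result, Theorem 10, says that the whole calculus does lift if the resolution is replaced by a suitable log terminal model. No hypothesis beyond normality is needed. The statements on rational, log terminal and quotient singularities follow (Corollaries 11, 13 and 14). Theorem 16 proves the conjecture recorded in [Ki].

The use of positivity of the cotangent bundle of an exceptional divisor comes from the work on cones just quoted. We combine it with the minimal model program [BCHM] and the orbifold semipositivity theorem of Campana and Păun [CP].

One case remains undecided. If a normal D-simple variety is not of log canonical type and its anticanonical algebra is not finitely generated, we obtain a small klt modification, but we do not prove that it is of klt type.

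**Notations and Conventions**

$A$: a normal domain of finite type over $\mathbb C$, of dimension $n\ge2$, with fraction field $L$; $X=\operatorname{Spec}A$.

$\mathrm{Diff}(A)$: the ring of $\mathbb C$-linear differential operators (DOs) $A\to A$.

A *model* is a normal variety $Y$ with a projective birational morphism $\pi:Y\to X$. A prime divisor $F\subset Y$ defines a *divisorial valuation* $v_F$ of $L$. Its *centre* is the generic point of $\pi(F)$.

Divisors have rational coefficients and keep their names when pushed forward to another model. For a nonzero ideal $J$, the divisor $[J]$ is defined by $J\mathcal O_Y=\mathcal O_Y(-[J])$ on any model where this sheaf is invertible.

The terms klt, dlt and lc are as in [KM], and $a(v;X,B)$ is the log discrepancy. We say that $X$ is of *klt type* (resp. *lc type*) if $(X,B)$ is klt (resp. lc) for some $B\ge0$ with $K_X+B$ $\mathbb Q$-Cartier.

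Let $S$ be normal and projective over an affine variety. A $\mathbb Q$-Cartier divisor $Q$ on $S$ is *pseudo-effective* if $Q+H$ is $\mathbb Q$-linearly equivalent to an effective divisor for every ample $\mathbb Q$-divisor $H$.

## 2 Polydifferential operators and their poles

In this Section we attach to an operator a divisor on each model, and a tensor on each boundary component of that model.

**Definition 1.** Let $\mathbf d=(d_1,\dots,d_r)$ and $d=\sum d_i$. A *polydifferential operator* (PDO) of *weight* $d$ on $A$ is a $\mathbb C$-multilinear map $\Delta:A^r\to A$ which is a DO of order $\le d_i$ in its $i$-th argument. PDOs on $L$ are defined in the same way.

A PDO is a linear form on a tensor product of jet modules. It therefore extends uniquely to every localization of $A$, and in particular to $L$.

**Example 2.** DOs, polyvector fields and the coefficients of a differential star product are PDOs. So are the elements of $\mathrm D_\sigma(A)=\operatorname{Hom}_A(\Lambda^\sigma,A)$, which moreover vanish as soon as one argument is constant. The values of such a PDO are the values of the corresponding linear form on the generators $d(f_1d(f_2\cdots df_r))$ of $\Lambda^\sigma$ (see [VV]).

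Let $U$ be smooth and $E\subset U$ a reduced normal crossing divisor. Write $T_U(-\log E)$ for the bundle of vector fields tangent to $E$. Let $\mathcal D_k(U,E)$ be the left $\mathcal O_U$-module spanned by products of at most $k$ such fields. It is a vector bundle, filtered by order with quotients $\mathrm{Sym}^iT_U(-\log E)$, $i\le k$. Put
$$\mathcal D_{\mathbf d}(U,E)=\mathcal D_{d_1}(U,E)\otimes_{\mathcal O_U}\cdots\otimes_{\mathcal O_U}\mathcal D_{d_r}(U,E),$$
using the left module structures. If $U$ has function field $L$, the rational sections of this bundle are the PDOs on $L$.

**Definition 3.** Let $Y$ be a model, $E\subset Y$ a reduced divisor and $\Delta\ne0$ a PDO on $L$. Outside a subset of codimension two, $(Y,E)$ is a smooth pair $(U,E)$. The *polar divisor* $Z(\Delta)=\sum z_PP$ is the smallest integral Weil divisor $Z$ such that $\Delta$ is a section of $\mathcal D_{\mathbf d}(U,E)\otimes\mathcal O_U(Z)$. We call $\Delta$ *logarithmic* on $(Y,E)$ if $Z(\Delta)\le0$.

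Clearly $Z(h\Delta)=Z(\Delta)-\operatorname{div}h$ for $h\in L^*$. By normality, a logarithmic PDO maps $\mathcal O_Y^r$ to $\mathcal O_Y$. If $\Delta$ is a PDO on $A$ and $E$ is exceptional, then $\pi_*Z(\Delta)\le0$.

For a component $F$ of $E$, the number $z_F$ depends only on $\Delta$ and $v_F$. Vector fields tangent to $F$ do not decrease $v_F$, so
$$v_F(\Delta(f_1,\dots,f_r))\ \ge\ \sum_i v_F(f_i)-z_F. \tag{1}$$

**Definition 4.** A divisorial valuation $v$ is *stable* if $v(\Delta(f_1,\dots,f_r))\ge\sum v(f_i)$ for all PDOs $\Delta$ on $A$ and all $f_i\in L$.

**Lemma 5.** *Suppose that $v$ is stable.*

*(i) The $\mathrm{Diff}(A)$-module $A$ has infinite length.*

*(ii) No nonzero $f\in A$ with $v(f)>0$ has a nonzero Bernstein–Sato polynomial.*

*(iii) If the centre of $v$ is a closed point $x$, then no $\Lambda^\sigma$, for a nonempty finite sequence $\sigma$, has a nonzero free direct summand at $x$.*

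*Proof.* (i) The ideals $\{f\in A: v(f)\ge k\}$ are nonzero submodules with zero intersection.

(ii) Suppose $P(s)f^{s+1}=b(s)f^s$ with $P(s)\in\mathrm{Diff}(A)[s]$. Specializing $s$ to a positive integer with $b(s)\neq0$ contradicts stability.

(iii) A free summand gives $\Delta\in\mathrm D_\sigma(A)$ and $f_i\in A$ such that $\Delta(f_1,\dots,f_r)$ does not vanish at $x$. After subtracting constants, all $f_i$ vanish at $x$. This contradicts stability. ∎

**Definition 6.** Let $S$ be normal, and let $\Theta=\sum\theta_PP$ and $Q=\sum q_PP$ be divisors with $0\le\theta_P\le1$. Let $s$ be a rational section of $T_S^{\otimes j}$. At a general point of a prime divisor $P$, take coordinates with $P=\{w_1=0\}$ and write $s=\sum_I s_I\,\partial_{i_1}\otimes\dots\otimes\partial_{i_j}$. Let $|I|_1$ be the number of indices in $I$ equal to $1$. We call $s$ *$(\Theta,Q)$-regular* if, for all $P$ and $I$,
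$$\operatorname{ord}_Ps_I\ \ge\ |I|_1\,\theta_P-q_P. \tag{2}$$

Condition (2) says that $w_1^{q_P}s$ is regular in the frame $w_1^{\theta_P}\partial_1,\partial_2,\dots$. It does not depend on the coordinates.

Now let $(Y,E)$ be a $\mathbb Q$-factorial lc pair with $E$ reduced. Let $F$ be a component of $E$ and $S\to F$ its normalization. Adjunction gives $(K_Y+E)|_S\sim_{\mathbb Q}K_S+B_S$, where $B_S\geq 0$ is the different [Ko1, §4.1].

**Lemma 7.** *Let $\Delta\neq0$ be a PDO of weight $d$ on $L$ whose polar divisor $Z$ has $z_F=0$. Then for some $0\le j\le d$ there is a nonzero $(B_S,Z|_S)$-regular section of $T_S^{\otimes j}$.*

*Proof.* Let $F'$ be a smooth branch of a normal crossing pair $(U',E')$, with equation $t=0$, and put $E''=(E'-F')|_{F'}$. There is a canonical exact sequence
$$0\to\mathcal O_{F'}\xrightarrow{\,t\partial_t\,}T_{U'}(-\log E')|_{F'}\to T_{F'}(-\log E'')\to0 .$$
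Use it to refine the order filtration of each $\mathcal D_{d_i}(U',E')|_{F'}$, and filter the tensor product lexicographically. This gives a filtration of $\mathcal D_{\mathbf d}(U',E')|_{F'}$ by subbundles, compatible with local isomorphisms. Each quotient is a tensor product of symmetric powers of $T_{F'}(-\log E'')$. It is therefore a direct summand of $T_{F'}(-\log E'')^{\otimes j}$ for some $j\le d$.

Apply this at the generic point of $F$. Since $z_F=0$, the restriction $\Delta|_F$ is defined and nonzero. Take the smallest step of the filtration containing it, and let $s\ne0$ be its image in the corresponding quotient.

We check (2) along a prime divisor $P\subset S$. Its image $V\subset Y$ has codimension two. Since $(Y,E)$ is lc and $V\subset E$, the variety $Y$ is klt at the generic point of $V$. By [GKKP, Prop. 9.3], a general point of $V$ has an analytic neighbourhood with a finite cover $q:U'\to U$, étale in codimension one, such that $U'$ is smooth. The divisor $E'=q^*E$ is reduced and $(U',E')$ is lc. Hence $E'$ has normal crossings at general points of $q^{-1}V$.

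Take a general point of $P$, and a branch $F'$ of $E'$ which covers the corresponding branch of $F$. The induced finite map $\rho:F'\to S$ has the form
$$(u,w_2,\dots)\mapsto(w_1=u^m,w_2,\dots).$$
Write $E''=\varepsilon\{u=0\}$ with $\varepsilon\in\{0,1\}$. Residues commute with pull-back, so $K_{F'}+E''=\rho^*(K_S+B_S)$. Thus the coefficient of $P$ in $B_S$ is $b=(m-1+\varepsilon)/m$, and $T_{F'}(-\log E'')$ has the frame
$$u^{\varepsilon}\partial_u=m\,w_1^{b}\,\partial_1,\quad\partial_2,\quad\dots$$

The pull-back of $\Delta$ is a section of the bundle $\mathcal D_{\mathbf d}(U',E')\otimes\mathcal O(q^*Z)$ outside codimension two, hence everywhere. Our filtration consists of subbundles. Therefore $\rho^*s$ is a holomorphic section of
$$T_{F'}(-\log E'')^{\otimes j}\otimes\mathcal O(\rho^*(Z|_S)).$$
In the frame above, this is (2). ∎

## 3 Positivity of polar divisors

In this Section we turn the tensor of Lemma 7 into a numerical condition on $Z(\Delta)$.We use the following theorem of Campana and Păun [CP, Thm. 1.3].

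**(CP)** *Let $\bar S$ be smooth and projective, and let $\bar\Theta=\sum\theta_iP_i$ be a simple normal crossing divisor with rational coefficients in $[0,1]$. Assume that $K_{\bar S}+\bar\Theta$ is pseudo-effective. Let $\kappa:S'\to\bar S$ be an adapted Kawamata cover. Let $\mathcal T$ be the orbifold tangent bundle on $S'$, locally generated by the $\kappa^*(w_i^{\theta_i}\partial_i)$. Then every torsion-free quotient of a tensor power of $\mathcal T^*$ has non-negative degree on $\kappa^*\alpha$, for every movable curve class $\alpha$ on $\bar S$.*

**Lemma 8.** *Let $(S,\Theta)$ be an lc pair, projective over an affine variety, with $K_S+\Theta$ semiample. Let $Q$ be $\mathbb Q$-Cartier. If a nonzero $(\Theta,Q)$-regular section $s$ of some $T_S^{\otimes j}$ exists, then $Q$ is pseudo-effective.*

*Proof.* If $j=0$, then $Q+\operatorname{div}s\ge0$. Assume $j\ge1$.

Let $\mu:S_1\to S$ be a log resolution. Let $\Theta_1$ be the strict transform of $\Theta$ plus the reduced exceptional divisor. By log canonicity, $K_{S_1}+\Theta_1\ge\mu^*(K_S+\Theta)$. Hence $K_{S_1}+\Theta_1$ is $\mathbb Q$-linearly equivalent to an effective divisor.

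The variety $S_1$ is projective over some $\mathbb A^N$. Choose a smooth projective compactification $\phi:\bar S\to\mathbb P^N$ on which the closure of $\Theta_1$ has simple normal crossings. The complement of $S_1$ is the preimage of the hyperplane at infinity. Let $R$ be a sum of sufficiently many general members of $\phi^*|\mathcal O(1)|$. Then $\bar\Theta=\overline{\Theta_1}+R$ satisfies the hypotheses of (CP).

The section $s$ is $(\bar\Theta,\bar Q)$-regular, where $\bar Q$ is the sum of the closure of the strict transform of $Q$, of $jR$, and of large multiples of the $\mu$-exceptional divisors and the divisors at infinity. Consequently $\kappa^*s$ generates a saturated line subsheaf $\mathcal O(M)\subset\mathcal T^{\otimes j}$ with $M+\kappa^*\bar Q\ge0$. Dualizing and applying (CP), we get
$$\kappa^*\bar Q\cdot\kappa^*\alpha\ \ge\ -M\cdot\kappa^*\alpha\ \ge\ 0$$
for all movable $\alpha$. By [BDPP], $\bar Q$ is pseudo-effective.

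Let $H$ be an ample $\mathbb Q$-divisor on $S$. After adding divisors at infinity, $\mu^*H$ extends to a big divisor $\bar H$ on $\bar S$. Then $\bar Q+\bar H$ is $\mathbb Q$-linearly equivalent to an effective divisor. Restrict this equivalence to $S_1$, where $R$ is principal, and push it forward to $S$. ∎

**Proposition 9.** *Let $Y$ be a $\mathbb Q$-factorial model. Let $(Y,E+\Gamma)$ be lc, with $E$ reduced, $\Gamma\ge0$ and $K_Y+E+\Gamma$ semiample. Let $Z$ be the polar divisor on $(Y,E)$ of a nonzero PDO $\Delta$ of weight $d$ on $L$. Then $Z+d\Gamma$ is pseudo-effective on the normalization $S$ of every component $F$ of $E$.*

*Proof.* Multiplying $\Delta$ by a rational function does not change the linear equivalence class of $Z$. We may therefore assume $z_F=0$.

Put $\Theta=B_S+\Gamma|_S$. By adjunction, $(S,\Theta)$ is lc and $K_S+\Theta$ is semiample. The tensor of Lemma 7 is $(B_S,Z|_S)$-regular. Since $|I|_1\le d$, it is also $(\Theta,(Z+d\Gamma)|_S)$-regular. Apply Lemma 8. ∎

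## 4 Lifting of differential calculus

In this Section we prove the main result and derive its consequences.

**Theorem 10 (Lifting theorem).** *Every normal affine variety $X=\operatorname{Spec}A$ has a $\mathbb Q$-factorial model $\pi:Y\to X$, with reduced exceptional divisor $E$, such that:*

*(i) the pair $(Y,E)$ is dlt, and in particular $Y$ is klt;*

*(ii) every nonzero PDO on $A$ is logarithmic on $(Y,E)$.*

*Thus every PDO on $A$ acts on the sheaf $\mathcal O_Y$, and $v_F$ is stable for each component $F$ of $E$.*

**Corollary 11.**

*(i) If $\mathrm{Diff}(A)$ is a simple ring, then $X$ has rational singularities.*

*(ii) Suppose that $A$ is D-simple. More generally, suppose that $A$ has finite length over $\mathrm{Diff}(A)$, or that every nonzero $f\in A$ has a nonzero Bernstein–Sato polynomial. Then $X$ has a small $\mathbb Q$-factorial klt model.*

*(iii) Under the hypothesis of (ii), $X$ is klt if $K_X$ is $\mathbb Q$-Cartier. It is of klt type if $\bigoplus_{m\ge0}\mathcal O_X(-mK_X)$ is finitely generated.*

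The strategy of the proof of Theorem 10 is to run the minimal model program on a resolution until Proposition 9 applies, with an arbitrarily small auxiliary boundary $\Gamma$. We then use the following standard form of the negativity lemma.

**Lemma 12.** *Let $D$ be a divisor on a $\mathbb Q$-factorial model $Y$ with $\pi_*D\le0$. If $D$ is pseudo-effective on the normalization of every exceptional prime divisor, then $D\le0$.*

*Proof.* Write $D=D^+-D^-$, with $D^\pm$ effective and without common components. Suppose $D^+\ne0$. It is exceptional, so $l=\dim\pi(\operatorname{Supp}D^+)\le n-2$.

Cut $Y$ by the preimages of $l$ very general hyperplane sections of $X$ and by $n-2-l$ very general very ample divisors. We obtain a normal surface $T$, generically finite over its image in $X$. The curve $C=D^+|_T$ is nonzero, complete and contracted by $\pi$. Hence $C^2<0$, and so $D\cdot C<0$.

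On the other hand, the components of $C$ pass through very general points of exceptional divisors. Pseudo-effectivity therefore gives $D\cdot C\ge0$, a contradiction. ∎

*Proof of Theorem 10.* Take a log resolution $W\to X$ obtained by successive blow-ups over the singular locus, with reduced exceptional divisor $E$. There is an effective divisor $G=\sum g_FF$ with support $E$ such that $-G$ is ample.

For small rational $t>0$ the pair $(W,E-tG)$ is klt. By [BCHM, Cor. 1.4.2], a minimal model program for it over $X$ terminates with a $\mathbb Q$-factorial model $Y_t$. By the base point free theorem, $K_{Y_t}+E-tG$ is semiample.

Choose a general effective $\Gamma\sim_{\mathbb Q}-tG$ on $W$ such that $(W,E+\Gamma)$ is dlt. The same program is a minimal model program for $K_W+E+\Gamma$. Hence $(Y_t,E+\Gamma)$ is dlt, and so is $(Y_t,E)$.

Let $\Delta\ne0$ be a PDO of weight $d$ on $A$, with polar divisor $Z$ on $(Y_t,E)$. By Proposition 9, the divisor
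$$Z-dtG\ \sim_{\mathbb Q}\ Z+d\Gamma$$
is pseudo-effective on the normalization of each component of $E$. Its push-forward to $X$ is $\le0$. Lemma 12 gives
$$z_F\le d\,t\,g_F \tag{3}$$
for every exceptional prime divisor $F\subset W$ which is not contracted on $Y_t$.

There are finitely many exceptional prime divisors on $W$. So there is a sequence $t_i\to0$ for which the same ones survive on every $Y_{t_i}$. Put $Y=Y_{t_1}$. This choice does not involve $\Delta$. Since $z_F$ depends only on $\Delta$ and $v_F$, letting $i\to\infty$ in (3) gives $z_F\le0$ for every exceptional $F\subset Y$. Stability follows from (1). ∎

*Proof of Corollary 11.* (i) We use an annihilator argument of the kind found in [VdB]. The ring $\mathrm{Diff}(A)$ acts on $\mathcal O_Y$, hence on $H^i(Y,\mathcal O_Y)$, extending the action of $A$. For $i>0$ this module is killed by a nonzero element of $A$. Its annihilator is therefore a nonzero two-sided ideal, and the module vanishes. Since $Y$ is klt, it has rational singularities. By the Leray spectral sequence, so does $X$.

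(ii) By Lemma 5 there is no stable valuation. Hence $E=0$ in Theorem 10.

(iii) If $K_X$ is $\mathbb Q$-Cartier, then $K_Y=\pi^*K_X$ by smallness, and $X$ is klt.

Suppose that the anticanonical algebra is finitely generated. Its Proj is a small model $X'$ on which $-K_{X'}$ is $\mathbb Q$-Cartier and ample. By normality, a PDO on $A$ is a PDO on every affine open subset of $X'$. A stable valuation for such a subset would thus be stable for $A$. Hence there is none, and $X'$ is klt by the argument just given. Choose a general effective $B'\sim_{\mathbb Q}-K_{X'}$ with $(X',B')$ klt. Its push-forward makes $X$ a klt pair. ∎

Without any simplicity hypothesis, the theorem produces canonical submodules. This is a counterpart of the stability of the test ideal of an $F$-split ring [Sm].

**Corollary 13.** *If $K_X$ is $\mathbb Q$-Cartier, the multiplier ideal $\mathcal J(X)\subset A$ is a $\mathrm{Diff}(A)$-submodule.*

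*Proof.* A nonzero $f\in A$ lies in $\mathcal J(X)$ if and only if $v(f)+a(v;X,0)>0$ for all divisorial $v$. It suffices to show that the stable valuations $v_F$, for $F\subset E$, already test this condition.

Write $\pi^*K_X=K_Y+B_Y$. If the inequality holds for these $v_F$, then $B_Y-\operatorname{div}f\le(1-\epsilon)E$ for some $\epsilon>0$. The pair $(Y,(1-\epsilon)E)$ is klt. Hence all log discrepancies of $(Y,B_Y-\operatorname{div}f)$ are positive, and these are the numbers $v(f)+a(v;X,0)$. ∎

**Corollary 14.** *For a normal affine surface the following are equivalent:*

*(a) $\mathrm{Diff}(A)$ is a simple ring;*

*(b) $A$ is D-simple;*

*(c) at each closed point, some $\Lambda^\sigma$, with $\sigma$ nonempty, has a nonzero free direct summand;*

*(d) $X$ has only quotient singularities.*

*Proof.* (a)⇒(b). If $I\subset A$ is a nonzero submodule, then $A/I$ has nonzero annihilator, so $I=A$.

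(b)⇒(c). Take $f\ne0$ vanishing at $x$ and a DO $\Delta$ with $\Delta(f)=1$. Then $\Delta-\Delta(1)$ defines a linear form on some $\Lambda^{(k)}$ which is surjective at $x$.

(c)⇒(d). By Lemma 5(iii), $E=0$ in Theorem 10. Hence $X=Y$ is a klt surface, and so has quotient singularities.

(d)⇒(a). This is classical for $\mathbb C^2/G$ [Ka], so it suffices to recall why simplicity is étale local. Let $A\to A'$ be étale, with $A'$ a domain. Jet modules commute with étale extension on either side. Hence $\mathrm{Diff}(A')=A'\otimes_A\mathrm{Diff}(A)$, and $A'\otimes_AI$ is a two-sided ideal whenever $I$ is. Thus simplicity descends from an étale covering. Conversely, iterated commutators show that a nonzero two-sided ideal of $\mathrm{Diff}(A')$ contains a nonzero element of $A'$, hence one of $A$. Thus simplicity ascends. ∎

**Remark 15.** (i) The model in Theorem 10 cannot always be smooth. For a quotient surface singularity it must be $X$ itself.

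(ii) Normality is needed in Corollary 11, since a cuspidal curve has a simple ring of DOs [SS]. The converse of Corollary 11 fails in dimension three, since the cone over a smooth cubic surface is klt and not D-simple [Ma].

(iii) Characteristic zero is needed. Over an algebraically closed field $k$ of characteristic $p\ge3$, the normal ring $k[x,y,z]/(z^p-x^{p+1}-y^{p+1})$ has a non-rational singularity. It is free over $k[x^q,y^q]$ for each power $q$ of $p$, and all $k[x^q,y^q]$-linear endomorphisms are DOs. A given nonzero element belongs to a basis for large $q$, so the ring is D-simple.

## 5 Varieties of log canonical type

In this Section we remove the finite generation hypothesis of Corollary 11(iii) for varieties of lc type.

**Theorem 16.** *Let $X$ be of lc type, and let $N\subset X$ be the closed set of points having no affine neighbourhood of klt type. Then the prime ideal of each irreducible component of $N$ is a $\mathrm{Diff}(A)$-submodule of $A$. If $A$ is D-simple, then $X$ is of klt type.*

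The strategy is the following. An operator which does not preserve such a prime makes a certain intersection number monotone along a minimal model program, and this bounds the number from below. An orthogonality lemma, proved in the Appendix, makes the same number arbitrarily small.

*Proof.* **Step 1: general boundaries.** Fix a rational $n$-form whose divisor $K_X$ is effective, and use it to define $K_Y$ on every model. Put $I_m=\Gamma(X,\mathcal O(-mK_X))\subset A$. Following [dFH], set
$$a_m(v_F)=1+\operatorname{ord}_FK_Y-\tfrac1m v_F(I_m).$$
Then $a_m\le a_{m'}$ when $m\mid m'$.

Let $B\ge0$ be a divisor on an open set $U\subset X$ with $m(K_U+B)$ Cartier. Local equations of $m(K_U+B)$ are sections of $I_m$. Hence $a(v;U,B)\le a_m(v)$ for $v$ centred in $U$. In particular $a_m\ge0$ for all sufficiently divisible $m$. From now on we consider only such $m\ge2$.

On a log resolution $W$ of $X$ and $I_m$, the function $a_m$ is the log discrepancy of the exceptional normal crossing divisor $B_W=\frac1m[I_m]-K_W$. Its zeros are therefore the divisorial monomial valuations at the strata of the coefficient one part of $B_W$.

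Let $s$ be a general linear combination of generators of $I_m$, and put $B_m=\frac1m\operatorname{div}s-K_X$. By Bertini's theorem on $W$, the pair $(X,B_m)$ is lc and $\lfloor B_m\rfloor=0$. Its valuations of log discrepancy zero are exactly the zeros of $a_m$.

The non-klt loci of these pairs have codimension at least two. They decrease as $m$ becomes more divisible, so they stabilize. By the two preceding observations, their stable value is $N$. In particular $X$ is of klt type if $N=\emptyset$, and the second assertion of the theorem follows from the first.

**Step 2: localization.** Let $x$ be the generic point of a component of $N$. Let $\mathfrak p$ be its ideal and $e\ge2$ its codimension. Suppose, for a contradiction, that a DO $\Delta$ of order $d\geq 1$ satisfies $\Delta(\mathfrak p)\not\subset\mathfrak p$.

Over $X\setminus N$ the algebra $\bigoplus I_m$ is finitely generated, as is every divisorial algebra on a klt pair [Ko2, Thm. 92]. Fix $m_0$ in the stable range such that $I_{km_0}=I_{m_0}^k$ outside $N$ for all $k$, and fix a resolution $W$ for $m_0$.

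Replace $X$ by an affine neighbourhood of $x$ in which $N=\overline{\{x\}}$ and every coefficient one stratum of $B_W$ dominates $N$. For $m_0\mid m$, the function $a_m$ has zeros. They are zeros of $a_{m_0}$, so they have centre $x$.

Choose $n-e$ general linear forms on the ambient affine space, and let $\Bbbk\subset L$ be the field they generate. The generic fibre $X_\Bbbk$ of the map they define is a normal, geometrically integral $\Bbbk$-variety of dimension $e$. On it, $N$ becomes the closed point $x$. All intersection numbers below are computed on models of $X_\Bbbk$. They are defined because one factor is always supported over $x$.

We need an estimate which is uniform in $m$. Let $v$ be a zero of $a_{m_0}$, monomial with weights $\alpha_i$ at the generic point $\eta$ of a stratum. For $h\in A$,
$$v(h)\le(\max\alpha_i)\operatorname{ord}_\eta(h)\le v(\mathfrak p)\operatorname{ord}_\eta(h).$$
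There are finitely many $\eta$. By Izumi's theorem [Re], any two divisorial valuations with centre $x$ are linearly comparable on $A_{\mathfrak p}$. Apply this to the $\operatorname{ord}_\eta$ and the Rees valuations of $\mathfrak pA_{\mathfrak p}$. We obtain a constant $C$, independent of $v$, such that for every nonzero ideal $J$ and every $k$,
$$v(J)\ge k\,v(\mathfrak p)\quad\Longrightarrow\quad[J]\ge\tfrac kC[\mathfrak p]\ \text{ over }X_\Bbbk. \tag{4}$$
Put $c=C^{1-e}\,[\mathfrak p]\cdot(-[\mathfrak p])^{e-1}$. This is a positive multiple of the multiplicity of $A_{\mathfrak p}$.

**Step 3: a monotone intersection number.** Let $m$ be any multiple of $m_0$. Take a $\mathbb Q$-factorial dlt modification $(Y,E+\Gamma)$ of $(X,B_m)$ [Ko1, §1.4]. Here $E$ is the reduced exceptional divisor, $\Gamma$ is the strict transform of $B_m$, and
$$K_Y+E+\Gamma=\pi^*(K_X+B_m)\sim_{\mathbb Q}0 .$$
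We have $E\ne0$, and $a_m(v_F)=0$ for every component $F$ of $E$.

Let $Z=\sum_{F\subset E}z_FF$ be the exceptional part of the polar divisor of $\Delta$. Apply (1) to an $f\in\mathfrak p$ with $\Delta(f)\notin\mathfrak p$. This gives
$$z_F\ge v_F(\mathfrak p)>0. \tag{5}$$

For rational $0<\tau\le1$ put
$$D_\tau=(1-\tau)d\,\Gamma-\tau Z .$$
Fix a rational $\tau_0>0$. By (5), for small $\delta>0$ the pairs $(Y,E+\Gamma+\delta D_\tau)$ are klt for all $\tau\in[\tau_0,1]$. Their log canonical divisors are $\mathbb Q$-linearly equivalent to $\delta D_\tau$. Their boundaries are big over $X$, because $\pi$ is birational.

By existence and finiteness of minimal models [BCHM, Cor. 1.1.5], $[\tau_0,1]$ is a finite union of closed rational intervals with the following property. For each interval there is a birational contraction $Y\dashrightarrow Y_i$ over $X$, with $Y_i$ $\mathbb Q$-factorial, such that for rational $\tau$ in that interval:

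- $D_\tau$ is semiample on $Y_i$;
- $\Gamma(Y_i,kD_\tau)=\Gamma(Y,kD_\tau)$ for sufficiently divisible $k$.

Define
$$g(\tau)=[\mathfrak p]\cdot D_\tau^{e-1}=\sum_{F\subset Y_i}v_F(\mathfrak p)\,(D_\tau^{e-1}\cdot F),$$
where $D_\tau$ is taken on $Y_i$ and the sum is over exceptional prime divisors. On a sufficiently high model, the pull-back of $kD_\tau$ from $Y_i$ is the moving part of the linear system $|kD_\tau|$ of $Y$. Hence the definitions on adjacent intervals agree, and $g$ is continuous and piecewise polynomial.

The pair $(Y_i,E+\Gamma)$ is crepant to $(X,B_m)$. So it is lc, and its log canonical divisor is $\mathbb Q$-linearly trivial. The non-exceptional part of the polar divisor of $\Delta$ is $\le0$. By Proposition 9, $Z+d\Gamma$ is therefore pseudo-effective on the normalization of every exceptional $F\subset Y_i$. Since $D_\tau$ is nef over $X$,
$$g'(\tau)=-(e-1)\sum_Fv_F(\mathfrak p)\,\big((Z+d\Gamma)\cdot D_\tau^{e-2}\cdot F\big)\le0 .$$
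As $\tau_0$ was arbitrary, $g(\tau)\ge g(1)$ for all rational $\tau\in(0,1]$.

To estimate $g(1)$, let $J_1=\Gamma(Y,-kZ)$ with $k$ sufficiently divisible. Put $M=\frac1k[J_1]$ and $M'=\frac1C[\mathfrak p]$. Over $X_\Bbbk$, both are supported over $x$ and have nef negatives. By (4) and (5), $M\ge M'$. Hence
$$g(1)-c=\sum_{i=0}^{e-2}(M-M')\cdot(-[\mathfrak p])\cdot(-M)^i\cdot(-M')^{e-2-i}\ge0 .$$
We conclude that
$$g(\tau)\ge c\qquad\text{for every multiple $m$ of $m_0$ and every rational }\tau\in(0,1]. \tag{6}$$

**Step 4: the contradiction.** Apply Lemma 17 of the Appendix to $X_\Bbbk$, with the constant $c/d^{e-1}$. It provides $m$ and $\epsilon$. Carry out Step 3 for this $m$.

Choose $\tau$ so small that $\lambda=\tau/((1-\tau)d)$ satisfies $\lambda z_F\le\epsilon\,v_F(\mathfrak p)$ for all $F\subset E$. We have
$$D_\tau\sim_{\mathbb Q}-(1-\tau)d\,(K_Y+E+\lambda Z).$$
For sufficiently divisible $k$ put $J=\Gamma\big(Y,-k(K_Y+E+\lambda Z)\big)$. Since $a_m(v_F)=0$ for $F\subset E$,
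$$J=\big\{h\in I_k:\ v_F(h)\ge\tfrac km v_F(I_m)+k\lambda z_F\ \text{ for all }F\subset E\big\}.$$
Thus $I_m^{k/m}\mathfrak p^{\epsilon k}\subset J\subset I_k$. Lemma 17 now gives
$$g(\tau)=\big((1-\tau)d\big)^{e-1}\,[\mathfrak p]\cdot\big(-\tfrac1k[J]\big)^{e-1}<c ,$$
which contradicts (6). ∎

## 6 Appendix

This Appendix proves the lemma used in Step 4. It is a local version of the orthogonality estimate of [BDPP], and the proof adapts their argument.

**Lemma 17.** *Let $X$ be a normal, geometrically integral affine variety of dimension $e\ge2$ over a field of characteristic zero. Let $x$ be a closed point, with ideal $\mathfrak p$. Let $I_m=\Gamma(X,\mathcal O(-mD))$ for an effective integral Weil divisor $D$, and assume that $I_{km_0}=I_{m_0}^k$ outside $x$ for all $k$.*

*Then for every $c>0$ there are a multiple $m$ of $m_0$ and a rational $\epsilon>0$ with the following property. If $m\mid k$, $\epsilon k\in\mathbb Z$ and $I_m^{k/m}\mathfrak p^{\epsilon k}\subset J\subset I_k$, then*
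$$[\mathfrak p]\cdot\big(-\tfrac1k[J]\big)^{e-1}<c .$$

*Proof.* We use two results on projective varieties of dimension $e$. Both can be checked over the algebraic closure of the ground field.

- *Siu's inequality* [La, Thm. 2.2.15]: $\operatorname{vol}(P-Q)\ge P^e-eP^{e-1}Q$ for nef $P,Q$.
- *Fujita's theorem* [La, Thm. 11.4.11]: the volume of a big divisor $P$ is $\limsup M_l^e/l^e$, where $M_l$ is the moving part of $|lP|$ on a resolution of its base ideal.

Choose a normal projective closure $\bar X$ of $X$ and an ideal sheaf $\bar I$ extending $I_{m_0}$. Choose an ample Cartier divisor $H$ on $\bar X$ such that $H-\frac1{m_0}[\bar I]$ and $H-[\mathfrak p]$ are nef.

Call $(J,k)$ *admissible* if $m_0\mid k$ and $I_{m_0}^{k/m_0}\mathfrak p^k\subset J\subset I_k$. Extend such a $J$ to $\bar X$ by gluing it to $\bar I^{k/m_0}$ outside $x$, and put
$$N_{J,k}=2H-\tfrac1k[J].$$
This divisor is nef. Indeed, it is nef over $\bar X$, and it is the sum of $H-\frac1{m_0}[\bar I]$, $H-[\mathfrak p]$ and an effective divisor supported over $x$.

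If $P\le Q$ are nef, then $P^e\le Q^e$. Hence
$$V=\sup_{m_0\mid m}N_{I_m,m}^{\,e}\ \le\ (2H)^e$$
is finite.

Let $N=N_{J,k}$ with $(J,k)$ admissible, and let $0<\mu\le1$ be rational. For sufficiently divisible $l$, every section of $l(N+\mu[\mathfrak p])$ is a section of $lN_{I_l,l}$. This is because the two divisors agree outside $x$, and a section of the reflexive ideal $I_l$ on a punctured neighbourhood of $x$ extends across $x$. The moving part of $|l(N+\mu[\mathfrak p])|$ is therefore at most $lN_{I_l,l}$. Fujita's theorem gives
$$\operatorname{vol}(N+\mu[\mathfrak p])\le V .$$

Now write $N+\mu[\mathfrak p]=(N+\mu H)-\mu(H-[\mathfrak p])$. Since $N\le2H$, we have
$$N^iH^{e-1-i}(H-[\mathfrak p])\le2^iH^e .$$
Siu's inequality then yields
$$V\ \ge\ N^e+e\mu\,[\mathfrak p]\cdot N^{e-1}-C_0\mu^2,\qquad C_0=e\,3^{e-1}H^e. \tag{7}$$

Choose $\mu$ with $C_0\mu<c$. Then choose $m$ and $0<\epsilon<1$ with
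$$V-(1-\epsilon)^eN_{I_m,m}^{\,e}<c\mu .$$
A pair $(J,k)$ as in the statement is admissible, and
$$N_{J,k}\ \ge\ N_{I_m,m}-\epsilon[\mathfrak p]\ =\ (1-\epsilon)N_{I_m,m}+\epsilon N_{I_m\mathfrak p^m,m}.$$
Both summands on the right are nef. Hence $N_{J,k}^e\ge(1-\epsilon)^eN_{I_m,m}^e>V-c\mu$. By (7),
$$[\mathfrak p]\cdot N_{J,k}^{e-1}<2c/e\le c .$$
Since $H$ is trivial near $x$, the left side equals $[\mathfrak p]\cdot(-\frac1k[J])^{e-1}$. ∎
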